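\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{enumitem}
\setenumerate{topsep=6pt,ref={\normalfont(\arabic*)},label={\normalfont(\arabic*)},itemsep=0pt}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\textup{D}}
\newcommand{\dd}{\,\textup{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\mc}{\mathcal}
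\newcommand{\mb}{\mathbb}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{\textbf{A singular minimizer of a smooth strongly polyconvex functional on $2\times2$ matrices}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Minimizers of smooth, strongly polyconvex functionals can be singular already for maps from the plane to the plane. Our example is the unique minimizer for its smooth boundary values, and it can be taken to be a bi-Lipschitz homeomorphism. Hence full regularity fails in every pair of dimensions in which the problem is vectorial.
\end{abstract}

\section{Introduction}

This paper concerns the regularity of minimizers of
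$$\mb E[u]\equiv\int_\Omega F(\D u)\dd x,\qquad u\colon\Omega\subset\R^n\to\R^m,$$
in the smallest dimensions in which the problem is vectorial, $m=n=2$. The integrand is smooth, has bounded second derivatives, and is strongly polyconvex.

\begin{definition}
A function $F\colon\R^{m\times n}\to\R$ is \emph{strongly polyconvex} if, for some $c>0$, the difference $F(B)-c|B|^2$ is a convex function of the minors of $B$. For $m=n=2$ this means that $F(B)=c|B|^2+G(B,\det B)$ with $G\colon\R^5\to\R$ convex.
\end{definition}

For such integrands minimizers exist, and they are smooth outside a closed null set \cite{Evans,AF}, whose dimension is less than $n$ \cite{KM,DKMS}. If $F$ is strongly convex, singularities may occur when $n\ge3$ \cite{Necas,SY,MS}, but by Morrey's theorem they do not occur when $n=2$ \cite{Morrey}. Guerra and Tione \cite{GT} recently showed that Morrey's theorem does not extend to polyconvex integrands, by constructing a singular minimizer $u\colon\R^2\to\R^6$.

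Their work leaves open the case of maps $u\colon\R^2\to\R^2$, which is the setting of planar Nonlinear Elasticity \cite{Ball77,Ball02}. Here the Euler--Lagrange system is known to have nowhere $C^1$ solutions \cite{MSv,Sz}, but these are not minimizers. Singular minimizers have been found under weaker assumptions on the integrand \cite{Bevan} and under an incompressibility constraint \cite{DB}. In the positive direction, \cite{GT2} gives regularity results for conformally invariant integrands. There are three reasons why the $2\times2$ case is rigid:
\begin{enumerate}
\item a singular minimizer cannot be $1$-homogeneous \cite{Phillips};
\item in \cite{GT} the integrand is nonnegative and vanishes on the range of $\D u$. For $2\times2$ matrices, strong polyconvexity forces $|\det(A-B)|\ge c|A-B|^2$ on a compact zero set. If this set is connected, the corresponding differential inclusion is elliptic and its solutions are $C^1$ \cite{Sverak};
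\item minimality cannot come from an estimate $\mb E[v]-\mb E[u]\ge c\|\D v-\D u\|_{L^2}^2$. Such an estimate gives $u\in W^{2,2}_{\rm loc}$ by difference quotients, and this excludes self-similar singularities.
\end{enumerate}

We show that singularities occur nonetheless.

\begin{theorem}\label{thm:main}
There are a smooth, strongly polyconvex integrand $F\colon\R^{2\times2}\to\R$, with $|F''|\le C$, and a Lipschitz map $u\colon\R^2\to\R^2$, smooth away from the origin and not differentiable at the origin, such that
$$\int_{\mb B^2}F(\D u)\dd x<\int_{\mb B^2}F(\D v)\dd x\qquad\text{for all }v\in u+W^{1,2}_0(\mb B^2,\R^2),\ v\ne u.$$
\end{theorem}

In particular, minimizers of strongly quasiconvex functionals on $\R^{2\times2}$ need not be $C^1$. When $\min\{m,n\}=1$, polyconvexity is convexity and minimizers are smooth by the classical theory. The first part of the next statement therefore settles the question of full regularity in all dimensions.

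\begin{corollary}\label{cor:main}
\begin{enumerate}
\item For all $m,n\ge2$ there is a smooth, strongly polyconvex integrand on $\R^{m\times n}$, with bounded second derivatives, and a Lipschitz map which is the unique minimizer in $\mb B^n$ for its boundary values and is singular exactly on an $(n-2)$-plane through the origin.
\item In Theorem \ref{thm:main}, $u$ can be chosen to be an orientation-preserving bi-Lipschitz homeomorphism, with $\|\D u-I\|_{L^\infty}$ as small as we wish. It then remains the unique minimizer after adding to $F$ a suitable convex function of the determinant which blows up as $\det\to0^+$.
\end{enumerate}
\end{corollary}

Our integrands are not frame indifferent, and we make no claim about that class.

\medskip

We now describe the example. It has the form
$$u=(U^1+\delta\alpha,\ U^2+\delta\alpha),\qquad 0<\delta\ll1.$$
Here $U$ is the folding map $(|x_1|,|x_2|)$, with its four folds smoothed inside thin cones, which we call layers. The function $\alpha$ is the real part of a logarithmic spiral of degree $1+i$, and it solves a scalar elliptic equation whose coefficients change abruptly across the layers. Informally, any strict convexity of $F$ across a fold creates a force which a homogeneous map cannot balance, and the role of the spiral is to balance it. This works if the determinant of the coefficient matrix increases, counterclockwise, across every layer.

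In Section \ref{sec:map} we construct $u$, together with the values $f$ and $P$ that $F$ and $F'$ should take at $\D u$. In Section \ref{sec:twopoint} we show that these data admit supporting polyaffine functions, and in Section \ref{sec:ext} we extend them to an integrand. The result is an inequality
\begin{equation}\label{eq:support}
F(\D u(x)+X)\ge f(x)+P(x):X+\pi(x)\det X+c_0\,\mc G(x,X),\qquad \mc G\ge0.
\end{equation}
The multiplier $\pi$ is not constant, so \eqref{eq:support} does not imply minimality by itself. In Section \ref{sec:min} we prove minimality by comparing a competitor, at each scale, with the translate of $u$ which fits it best. This is how we get around the third difficulty above.

Several ideas come from earlier work. Oscillation in $\log|x|$ is the basis of \cite{GT}, where it is attributed to Kirchheim and \v Sver\'ak, and Proposition \ref{prop:ext} is a variant of \cite[Lemmas 3.1 and 3.3]{GT}. Building an integrand from null Lagrangians along a given map is the method of \cite{SY}. Functionals containing a variable multiple of the determinant are studied in \cite{BKV}. The integrand of Subsection \ref{subsec:layer} extends the classical formula for a laminate of two conductors, and modulating a translation parameter is a standard device in stability theory.

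\section{The map and its stress}\label{sec:map}

We first fix notation, then introduce an auxiliary integrand which describes the layers, and construct the spiral. The map $u$ is defined in Subsection \ref{subsec:data}.

\subsection{Notation}

Let $J$ be the rotation by $90^\circ$, $\nabla^\perp\equiv J\nabla=(-\p_2,\p_1)$, and $a\wedge b\equiv a_1b_2-a_2b_1$. The rows of a matrix $X$ are $X^1,X^2$, so that $\det X=X^1\wedge X^2$. We use polar coordinates $(r,\theta)$, and we write $t=\log r$ and $\p_t=x\cdot\nabla$. A function is \emph{periodic} if it is invariant under $x\mapsto e^{2\pi}x$. Periodic functions on $\R^2\setminus\{0\}$ live on a torus $\T$, with the flat distance $d_\T$ given by the coordinates $(t,\theta)$. Our construction will be symmetric under
$$T\equiv e^{-\pi/2}J,\qquad T^4=e^{-2\pi}I.$$

Fix a smooth even function $\phi$ with $\phi(\sigma)=|\sigma|$ for $|\sigma|\ge1$ and $\phi''>0$ in $(-1,1)$. For small $w>0$ let
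$$U^2(x)\equiv w|x_1|\,\phi\Big(\frac{x_2}{w|x_1|}\Big),\qquad U^1(x_1,x_2)\equiv U^2(x_2,x_1),$$
with $U^2(0,x_2)=|x_2|$. The four components of $L\equiv\{|x_2|<w|x_1|\}\cup\{|x_1|<w|x_2|\}$ are the \emph{layers}. The four components of the rest of $\R^2\setminus\{0\}$ are the \emph{sectors}, and there $U=(|x_1|,|x_2|)$. For $x_1>0$ we write
$$s\equiv x_2/x_1,\qquad \nabla U^2=p(s)=(\nu(s),\lambda(s)).$$
Then $\lambda(s)=\phi'(s/w)$, and
\begin{equation}\label{eq:p}
\nu'=-s\lambda',\qquad 0\le\lambda'\le C/w,\qquad |\nu|\le Cw,\qquad p=(0,\pm1)\ \text{ for }\pm s\ge w.
\end{equation}
We will also use the cones
$$\mc C\equiv\{x_1>0,\ |s|\le\tfrac12\},\qquad \mc C'\equiv\{x_1>0,\ |s|\le1/w\},$$
on which $U^1=x_1$.

\subsection{An integrand for the layers}\label{subsec:layer}

Let $\ba^\pm=(a^\pm_{ij})$ be symmetric positive definite matrices, $\mc E$ a quadratic form on $\R^2$, and $c_*\in\R$. Let $b_1,b_2,b_3$ be the affine functions of $\lambda$ such that
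$$(b_1,b_2,b_3)(\pm1)=\frac{(\det\ba^\pm,\ 1,\ a_{12}^\pm)}{a_{22}^\pm}.$$
A dot will denote the derivative in $\lambda$. For $z,\xi\in\R^2$ and $p=(\nu,\lambda)$, with $|\lambda|\le1$ and $\nu$ small, set
\begin{gather*}
\eta_\lambda(z)\equiv b_1z_1+b_3z_2,\qquad \vartheta_\lambda(z)\equiv b_2z_2-b_3z_1,\qquad Q_p(z)\equiv b_1z_1^2+b_2z_2^2-2\nu\,\mc E(z),\\
\mc N_z(p,\xi)\equiv\eta_0(z)\,\xi_1+z_2\,\xi_2+\dot\eta(z)\,\xi\wedge p-\tfrac12Q_p(z)+c_*(1-\lambda).
\end{gather*}
The form $Q_p$ is positive definite, so we may define
$$\mc F(p,\xi)\equiv\max_{z\in\R^2}\mc N_z(p,\xi)=\tfrac12\,\ba_p\,\xi\cdot\xi+c_*(1-\lambda),$$
where the symmetric matrix $\ba_p$ depends smoothly on $p$. From now on $z$ is the maximizer, which is linear in $\xi$. Differentiating $\mc N_z$ in $z$, $\xi$ and $p$, we find
\begin{align}
\xi&=(z_1,\ \vartheta_0(z)+\lambda\dot\vartheta(z))+\nu R_p\,z,\label{eq:xi}\\
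\ba_p\,\xi&=(\eta_0(z)+\lambda\dot\eta(z),\ z_2-\nu\dot\eta(z)),\label{eq:flux}\\
\p_p\mc F&=\big(\mc E(z)-\dot\eta(z)\xi_2,\ \ \dot\eta(z)\xi_1-\tfrac12(\dot b_1z_1^2+\dot b_2z_2^2)-c_*\big),\label{eq:Fp}
\end{align}
for a smooth matrix function $R_p$. In particular $\ba_p$ is positive definite, and $\ba_{(0,\pm1)}=\ba^\pm$. If $(\tilde p,\tilde\xi)$ is a second point, with maximizer $\tilde z$, then
\begin{align}
\mc N_z(\tilde p,\tilde\xi)&=\mc F(p,\xi)+\ba_p\xi\cdot(\tilde\xi-\xi)+\p_p\mc F(p,\xi)\cdot(\tilde p-p)+\dot\eta(z)\,(\tilde\xi-\xi)\wedge(\tilde p-p),\label{eq:N}\\
\mc F(\tilde p,\tilde\xi)&=\mc N_z(\tilde p,\tilde\xi)+\tfrac12Q_{\tilde p}(\tilde z-z).\label{eq:Fgap}
\end{align}

\subsection{The spiral}

The key point of the next result is the positivity of the constant $\fs_0$.

\begin{proposition}\label{prop:spiral}
There are $c,C,\fs_0>0$ and a quadratic form $\mc E$ such that, for all small $w>0$, one can find $\ba^\pm$ and $c_*$, converging as $w\to0$ to positive definite matrices and to a constant, and smooth functions $\alpha,\beta,W$ on $\R^2\setminus\{0\}$ with the properties below. We write $\xi=\nabla\alpha$ and $\Sigma=\nabla^\perp\beta$, and for $x\in\mc C'$ we let $z(x)$ be the maximizer associated with $(p(s),\xi(x))$.
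\begin{enumerate}
\item\label{s:sym} $\alpha\circ T=e^{-\pi/2}\alpha$, $\beta\circ T=e^{-\pi/2}\beta$ and $W\circ T=W$.
\item\label{s:sector} In each sector $\textup{d}W=\Sigma\cdot\textup{d}\xi$. For $x,y$ in the same sector, $|\xi(y)-\xi(x)|\ge c\,d_\T(x,y)$ and
$$W(y)-W(x)-\Sigma(x)\cdot(\xi(y)-\xi(x))\ge c|\xi(y)-\xi(x)|^2.$$
\item\label{s:cone} In $\mc C$ we have $W=\mc F(p,\xi)$ and $\Sigma=\ba_p\xi$. Along each ray of $\mc C$, $z$ has the form $\Re(e^{it}Z)$ and describes a nondegenerate ellipse.
\item\label{s:far} If $x\in\mc C$ has $|s|\le\frac14$ and $y\in\mc C'\setminus\mc C$, then $W(y)-\mc N_{z(x)}(p(y),\xi(y))\ge c$.
\item\label{s:slack} There is a smooth periodic function $\fs$ on $\mc C$ such that
$$Y\equiv\p_p\mc F(p,\xi)+\fs\,(1,s)\quad\text{is divergence free},\qquad|\fs-\fs_0|\le C(|s|+w).$$
\item\label{s:bounds} The functions $\xi,\Sigma,W$, and in $\mc C$ also $Y$ and $|x||\D z|$, are bounded by $C$. The functions $|x||\D\xi|$, $|x||\D\Sigma|$ and $|x||\D Y|$ are bounded by $C(1+w^{-1}\mathbf 1_L)$.
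\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a model solution.} We look for a $0$-homogeneous field $\ba$ of symmetric positive definite matrices, and complex functions $\Psi=r^{1+i}\hat\Psi(\theta)$, $\Phi=r^{1+i}\hat\Phi(\theta)$, such that
\begin{equation}\label{eq:system}
\ba\nabla\Psi=\nabla^\perp\Phi,\qquad\ba(Jx)=J\ba(x)J^{\mathsf T},\qquad(\Psi,\Phi)(Jx)=i\,(\Psi,\Phi)(x).
\end{equation}
We then take $\alpha=\Re\Psi$ and $\beta=\Re\Phi$, which satisfy \ref{s:sym}. The first equation in \eqref{eq:system} reads
$$\ba\big((1+i)\hat\Psi e_r+\hat\Psi'e_\theta\big)=(1+i)\hat\Phi e_\theta-\hat\Phi'e_r.$$
This is a linear ODE for $(\hat\Psi,\hat\Phi)$, whose coefficients are smooth functions of $(\theta,\ba)$. Moreover $\nabla\Psi=r^i\,\Xi$, where $\Xi\in\C^2$ is a smooth function of $(\theta,\ba,\hat\Psi,\hat\Phi)$.

For $\Im\mu>0$, the matrix
$$\ba^\mu\equiv\frac1{\Im\mu}\begin{bmatrix}|\mu|^2&-\Re\mu\\-\Re\mu&1\end{bmatrix}$$
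has determinant $1$ and satisfies $\ba^\mu(1,\mu)=iJ(1,\mu)$. If $\ba=\ba^\mu$ in the first quadrant, the solution with $(\hat\Psi,\hat\Phi)(0)=(1,i(1-2\gamma))$, $\gamma\in\C$, is therefore
$$(\Psi,\Phi)=(1-\gamma)(x_1+\mu x_2)^{1+i}\,(1,i)+\gamma\,(x_1+\bar\mu x_2)^{1+i}\,(1,-i).$$
It satisfies $(\hat\Psi,\hat\Phi)(\pi/2)=i\,(\hat\Psi,\hat\Phi)(0)$ if and only if
\begin{equation}\label{eq:closure}
(1-\gamma)(\mu^{1+i}-i)=0,\qquad\gamma\,(\bar\mu^{1+i}-i)=0.
\end{equation}
Let $\mu_0\equiv e^{\pi(1+i)/4}$. Since $\mu_0^{1+i}=i$ and $\bar\mu_0^{1+i}=e^{\pi/2}$, the point $(\mu,\gamma)=(\mu_0,0)$ is a nondegenerate solution of \eqref{eq:closure}. Extending by symmetry, we obtain a solution of \eqref{eq:system} with piecewise constant $\ba$, which we call the model. For the model, $z=(\p_1\alpha,\p_1\beta)$ and
\begin{equation}\label{eq:model}
z_1-iz_2=(1+i)(x_1+\mu^\pm x_2)^i\quad\text{for }x_1\ge0,\ \pm x_2\ge0,\qquad\mu^+=\mu_0,\quad\mu^-=-1/\mu_0.
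\end{equation}
Thus $|z|$ is a strictly decreasing function of $\theta\in[-\frac\pi2,\frac\pi2]$. Also $z$, and hence $\xi$, embeds the image in $\T$ of each of these two closed quadrants onto an annulus.

\medskip
\emph{Step 2: perturbation of the model.} Fix a nonzero smooth function $\chi_0\ge0$ supported in $(\frac\pi6,\frac\pi3)$. Let $\e\ge0$ be small, let $(\mu,\gamma)$ be near $(\mu_0,0)$, and put $\theta_w=\arctan w$. On $[\theta_w,\frac\pi2-\theta_w]$ we solve the ODE of Step 1 coupled with
\begin{equation}\label{eq:aode}
\p_\theta\ba=-\e\chi_0(\theta)\Re\big(J\Xi\otimes J\overline\Xi\big),
\end{equation}
starting from $\ba=\ba^+\equiv\ba^\mu$ and $(\hat\Psi,\hat\Phi)=(1,i(1-2\gamma))$. Define $\ba^-\equiv J^{\mathsf T}\ba(\frac\pi3)J$. As the right-hand side of \eqref{eq:aode} is negative semidefinite and not identically zero,
\begin{equation}\label{eq:dets}
\det\ba^-<\det\ba^+\qquad\text{if }\e>0.
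\end{equation}
In the next layer we set $\ba(Jx)=J\ba_{p(s)}J^{\mathsf T}$, $|s|\le w$, and we continue the linear ODE up to $\theta=\frac\pi2+\theta_w$. We impose
\begin{equation}\label{eq:closure2}
(\hat\Psi,\hat\Phi)(\tfrac\pi2+\theta_w)=i\,(\hat\Psi,\hat\Phi)(\theta_w).
\end{equation}

In the variable $\sigma=s/w\in[-1,1]$, the right-hand side of the ODE in the layer is $w$ times a function which is smooth up to $w=0$. So \eqref{eq:closure2} is a smooth equation in $(\mu,\gamma,\e,w)$. For $w=0$ it does not involve $\mc E$, and for $\e=w=0$ it is \eqref{eq:closure}. By the implicit function theorem it has a nondegenerate solution for $w=0$ and every small $\e$. We will fix a small $\e>0$ in Step 3, and choose $\mc E$ in Step 4 in terms of this solution only. A second application of the implicit function theorem then solves \eqref{eq:closure2} for all small $w$, smoothly in $w$. Extending by symmetry, we get a smooth solution of \eqref{eq:system}, with $\ba=\ba_{p}$ in $\mc C$.

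In the layer contained in $\mc C$, the functions $\xi,\Sigma,z$ are smooth in $(\sigma,t,w)$ up to $w=0$. At $w=0$, \eqref{eq:xi}--\eqref{eq:flux} give $z=\Re\big((1+i)e^{it}(\hat\Psi,\hat\Phi)(0)\big)$, which does not depend on $\sigma$. Call this function $z^0(t)$. It follows that $|x|\D z$ is also smooth in $(\sigma,t,w)$ up to $w=0$, and that
\begin{equation}\label{eq:z0}
|x||\D z|\le C,\qquad|z-z^0|+|\p_tz-\p_tz^0|\le C(|s|+w)\qquad\text{in }\mc C.
\end{equation}
This gives the bounds for $\xi,\Sigma,z$ in \ref{s:bounds}.

\medskip
\emph{Step 3: the function $W$.} Since $\xi=\Re(r^i\Xi)$ and $J\Xi\cdot\Xi=0$, \eqref{eq:aode} shows that
$$(\p_\theta\ba)\,\xi\cdot\xi=-\tfrac14\e\chi_0\,|J\Xi\cdot\overline\Xi|^2$$
depends only on $\theta$ in the sector of the first quadrant. There we define
$$W\equiv\tfrac12\ba\xi\cdot\xi-\tfrac12\int_{\theta_w}^\theta(\p_\theta\ba)\,\xi\cdot\xi\dd\theta,$$
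so that $\textup{d}W=\Sigma\cdot\textup{d}\xi$. For $\theta\ge\frac\pi3$, the difference $W-\frac12\ba\xi\cdot\xi$ is a constant of size $O(\e)$, and we call it $2c_*$. With this choice, setting $W=\mc F(p,\xi)$ in $\mc C$ and $W\circ T=W$ extends $W$ smoothly to $\R^2\setminus\{0\}$.

Suppose that $\e$ is small, and that $w$ is small in terms of $\e$. Then $z$ is uniformly close to \eqref{eq:model} in $\mc C'$, which gives \ref{s:cone}. In the sector of the first quadrant, $\xi$ is $C^1$-close to the model in the variables $(t,\theta)$. Hence $|\xi(y)-\xi(x)|\ge c\,d_\T(x,y)$ there. Moreover $\Sigma-\ba^+\xi$ is $O(\e)$ in $C^1$. Integrating $(\Sigma-\Sigma(x))\cdot\textup{d}\xi$ along a shortest path from $x$ to $y$, we find that the left-hand side of the last inequality in \ref{s:sector} equals
$$\tfrac12\ba^+(\xi(y)-\xi(x))\cdot(\xi(y)-\xi(x))+O(\e\,d_\T(x,y)^2).$$
This proves \ref{s:sector}.

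In $\mc C'$ we have $W=\mc F(p,\xi)+O(\e)$. For $x,y$ as in \ref{s:far}, the strict monotonicity of $|z|$ in the model gives $|z(y)-z(x)|\ge c$. Now \ref{s:far} follows from \eqref{eq:Fgap}. The constants in this step do not depend on $\e$, and we fix $\e>0$ small enough for these conclusions to hold.

\medskip
\emph{Step 4: the function $\fs$.} Let $g\equiv x_1\ddiv[\p_p\mc F(p,\xi)]$ in $\mc C$. As $x_1\ddiv(\fs\,(1,s))=\p_t\fs+\fs$, the field $Y$ is divergence free if
$$\fs(x)\equiv-\int_0^1g(\varrho x)\dd\varrho .$$
We omit the argument $z$ of $\mc E,\eta_0,\vartheta_0,\dot\eta,\dot\vartheta$. From \eqref{eq:Fp} and $\p_1\xi_2=\p_2\xi_1$ we get
$$g/x_1=\p_1\mc E+\xi_1\p_2\dot\eta-\xi_2\p_1\dot\eta-\dot b_1z_1\p_2z_1-\dot b_2z_2\p_2z_2 .$$
In particular $g$ and $\fs$ are smooth in $(\sigma,t,w)$ up to $w=0$ in the layer, which completes the proof of \ref{s:bounds}. By \eqref{eq:xi} and \eqref{eq:z0},
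$$g/x_1=\p_1\mc E-(\vartheta_0+\lambda\dot\vartheta)\,\p_1\dot\eta-\dot\vartheta\,\p_2z_2+O(w/x_1).$$
On the other hand $\ddiv\Sigma=0$ and $\p_1\lambda=\p_2\nu$, so \eqref{eq:flux} gives
$$\p_2z_2=-\p_1\eta_0-\lambda\,\p_1\dot\eta+O(w/x_1).$$
When we substitute this, the terms containing $\lambda$ cancel. Using $x_1\p_1=\p_t-x_2\p_2$ and \eqref{eq:z0}, we arrive at
$$g=\p_t\mc E(z^0)+g^0+O(|s|+w),\qquad g^0\equiv\dot\vartheta(z^0)\,\p_t\eta_0(z^0)-\vartheta_0(z^0)\,\p_t\dot\eta(z^0),$$
where the coefficients $b_j$ in $g^0$ are those for $w=0$.

The function $g^0$ is a linear combination of $1,\cos2t,\sin2t$. Denoting averages in $t$ by $\langle\cdot\rangle$, and integrating by parts,
$$\langle g^0\rangle=\big(\dot b_1b_2(0)-\dot b_2b_1(0)\big)\langle z^0_1\,\p_tz^0_2\rangle=\frac{\det\ba^+-\det\ba^-}{2a_{22}^+a_{22}^-}\,\langle z^0_1\,\p_tz^0_2\rangle .$$
For the model the last average equals $-1$, by \eqref{eq:model}. So for small $\e>0$, \eqref{eq:dets} yields
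$$\fs_0\equiv-\langle g^0\rangle>0 .$$
Since $z^0$ describes a nondegenerate ellipse, every linear combination of $\cos2t$ and $\sin2t$ is a quadratic form in $z^0$. We can thus choose $\mc E$ with $\p_t\mc E(z^0)=\langle g^0\rangle-g^0$. Then $g=-\fs_0+O(|s|+w)$, and \ref{s:slack} follows.
\end{proof}

We fix $s_1\in(0,\frac14]$ such that, for all small $w$,
\begin{equation}\label{eq:s1}
\fs\ge\fs_0/2\qquad\text{for }|s|\le s_1 .
\end{equation}

\subsection{Definition of the map and of the stress}\label{subsec:data}

Let $\delta>0$ be small and let $w\equiv\kappa\delta^2$, where $\kappa\in(0,1]$ will be fixed in Section \ref{sec:twopoint}. We define
\begin{equation}\label{eq:u}
u\equiv(U^1+\delta\alpha,\ U^2+\delta\alpha),\qquad A\equiv\D u .
\end{equation}
This map is Lipschitz and smooth away from the origin. It satisfies $u(e^{2\pi}x)=e^{2\pi}u(x)$ and is not linear, so it is not differentiable at the origin.

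The leading part of the stress has the potential
$$V_0\equiv\frac{x_1x_2}{U^1+U^2},\qquad V_0\circ J=-V_0 .$$
In $\mc C'$ we have $V_0=x_1h(s)$, where $h(s)=s/(1+w\phi(s/w))$ is odd and $|h''|\le C$. Also
\begin{equation}\label{eq:V0}
\nabla^\perp V_0=(-h',\,h-sh'),\qquad\text{which equals }\ \frac{(-1,\ s|s|)}{(1+|s|)^2}\ \text{ if }|s|\ge w .
\end{equation}
Let $f_0$ be the $0$-homogeneous, $J$-invariant function which vanishes in the sectors and equals $\int_{-w}^sh\lambda'$ in $\mc C$. It is smooth because $h\lambda'$ is odd, and $|f_0|\le Cw$.

In $\mc C$, the periodic field $Y$ has a stream function vanishing at the origin. We multiply it by a fixed $0$-homogeneous cut-off, supported in the interior of $\mc C$ and equal to $1$ for $|s|\le\frac14$. We extend the product to a function $V_1$ with $V_1\circ T=-e^{-\pi/2}V_1$. Thus $\nabla^\perp V_1=Y$ for $x_1>0$, $|s|\le\frac14$. Let $\chi$ be smooth and $0$-homogeneous, with $\chi\circ J=1-\chi$ and $\chi=1$ in $\mc C$. We set
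\begin{gather*}
P^1\equiv\nabla^\perp\big(-V_0+\delta\chi\beta-\delta^2V_1\big),\qquad P^2\equiv\nabla^\perp\big(V_0+\delta(1-\chi)\beta+\delta^2V_1\big),\\
f\equiv f_0+\delta^2W .
\end{gather*}
Note that $P^1+P^2=\delta\Sigma$. Composition with $T$ leaves $f$ invariant, while it exchanges the rows of $A$, and those of $P$, and rotates them by $J$. We claim that
\begin{equation}\label{eq:EL}
\ddiv P=0,\qquad\textup{d}f=P:\textup{d}A\qquad\text{in }\R^2\setminus\{0\}.
\end{equation}
The first identity is clear. In the sectors, $P:\textup{d}A=\delta^2\Sigma\cdot\textup{d}\xi=\textup{d}f$. In the layer contained in $\mc C$, we have $(1,s)\cdot\textup{d}p=0$ by \eqref{eq:p}, and so
$$P:\textup{d}A=(\nabla^\perp V_0+\delta^2Y)\cdot\textup{d}p+\delta^2\Sigma\cdot\textup{d}\xi=h\dd\lambda+\delta^2\dd\mc F(p,\xi)=\textup{d}f .$$
The other layers follow by symmetry.

Finally, we define periodic functions $\pi,\tau_1,\tau_2$. In $\mc C$, let $\pi$ and $\tau_1$ be the products of the above cut-off with $\delta\dot\eta(z)$ and $\delta\dot\vartheta(z)$ respectively, and let $\tau_2=0$. We extend them by the rules
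$$\pi\circ T=-\pi,\qquad\tau_1\circ T=\tau_2,\qquad\tau_2\circ T=\tau_1,$$
and by zero outside the four rotated copies of $\mc C$. Proposition \ref{prop:spiral}\ref{s:bounds} gives
\begin{gather}
|A|+|P|+|f|\le C,\qquad|\pi|+|\tau_i|+|x|\big(|\nabla\pi|+|\nabla\tau_i|\big)\le C\delta,\label{eq:b1}\\
|x|\big(|\D P|+\delta|\D A|\big)\le C\big(1+\delta w^{-1}\mathbf 1_L\big).\label{eq:b2}
\end{gather}

\section{The two-point inequality}\label{sec:twopoint}

In this section we prove \eqref{eq:support} for matrices in the range of $A$. We begin by defining $\mc G$. Let $\rho$ be a smooth, $0$-homogeneous, $J$-invariant function with values in $[0,1]$, equal to $1$ for $\frac12\le|s|\le2$ and to $0$ for $|s|\le\frac14$. Let $\Theta\ge0$ be a smooth convex function of $|X|$, independent of $\delta$, which vanishes on all differences $A(y)-A(x)$ and satisfies
\begin{equation}\label{eq:Theta}
\Theta(X)\le C|X|^2,\qquad|X|^2\le C(1+\Theta(X)).
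\end{equation}
For $x\ne0$ and $X\in\R^{2\times2}$, set
\begin{gather*}
q(x,X)\equiv\frac{x_1^2}{|x|^2}\,|X^1-\tau_1X^2|^2+\frac{x_2^2}{|x|^2}\,|X^2-\tau_2X^1|^2,\qquad H(X)\equiv\sqrt{\delta^2+|X^1-X^2|^2}-\delta,\\
\mc G(x,X)\equiv q(x,X)+\rho(x)H(X)+\Theta(X).
\end{gather*}
The function $\mc G$ is smooth, nonnegative, periodic in $x$ and convex in $X$. Given $x,y\neq0$, we write $\Delta$ for the increment of a function from $x$ to $y$, and we let
$$\Gamma(x,y)\equiv\Delta f-P(x):\Delta A-\pi(x)\det\Delta A .$$

\begin{proposition}\label{prop:twopoint}
There are $\kappa\in(0,1]$ and $c_0>0$ such that, for all small $\delta$, the map $A$ is an embedding of $\T$ and
\begin{equation}\label{eq:twopoint}
\Gamma(x,y)\ge c_0\big(\mc G(x,\Delta A)+\delta^4|\Delta A|^2\big)\qquad\text{for all }x,y\ne0 .
\end{equation}
\end{proposition}

\begin{proof}
Both sides of \eqref{eq:twopoint} are invariant under $(x,y)\mapsto(Tx,Ty)$, so we may assume that $x_1>0$ and that the slope $s$ of $x$ satisfies $|s|\le1$. In this proof $c$ and $C$ do not depend on $\kappa$ or $\delta$. Functions without an argument are evaluated at $x$.

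If $|s|\le s_1$ and $y\in\mc C'$ has slope $\tilde s$, then \eqref{eq:p} gives
$$I\equiv-(1,s)\cdot\Delta p=\int_s^{\tilde s}(\sigma-s)\lambda'(\sigma)\dd\sigma\ge c\,w\,|\Delta\lambda|^2 .$$
For such points, by \eqref{eq:N},
\begin{equation}\label{eq:G2}
\Delta W-\Sigma\cdot\Delta\xi-Y\cdot\Delta p-\dot\eta(z)\,\Delta\xi\wedge\Delta p=W(y)-\mc N_{z}(p(y),\xi(y))+\fs I .
\end{equation}

\emph{Case 1: $x$ and $y$ lie in the same sector.} Both rows of $\Delta A$ equal $\delta\Delta\xi$, so $\det\Delta A=H(\Delta A)=0$. By Proposition \ref{prop:spiral}\ref{s:sector},
$$\Gamma=\delta^2(\Delta W-\Sigma\cdot\Delta\xi)\ge c|\Delta A|^2,$$
and \eqref{eq:twopoint} follows.

\medskip
\emph{Case 2: $|s|\le s_1$ and $y\in\mc C$.} Put $a\equiv|\Delta\lambda|$. The rows of $\Delta A$ are $\delta\Delta\xi$ and $\Delta p+\delta\Delta\xi$, so $\det\Delta A=\delta\,\Delta\xi\wedge\Delta p$. From \eqref{eq:G2}, \eqref{eq:Fgap} and \eqref{eq:V0} we obtain the identity
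$$\Gamma=\Gamma_0+\delta^2\big(\tfrac12Q_{p(y)}(\Delta z)+\fs I\big),\qquad\Gamma_0\equiv\int_s^{\tilde s}\big[h(\sigma)-h(s)-h'(s)(\sigma-s)\big]\lambda'(\sigma)\dd\sigma .$$
We claim that
$$\Gamma_0\ge c\,s^2a^2-CwI .$$
If $|s|\le2w$, this holds because $|\Gamma_0|\le CwI$ and $s^2a^2\le CwI$. If $s\ge2w$, we may assume $\tilde s<s$, as otherwise $a=\Gamma_0=0$. For $|\sigma|\le w$ we have
$$h(s)+h'(s)(\sigma-s)-h(\sigma)=\frac{s^2}{(1+s)^2}+\sigma h'(s)-h(\sigma)\ge\frac{s^2}4-Cws .$$
Since $I\ge sa/2$ and $a\le2$, the claim follows. The case $s\le-2w$ is symmetric.

Recall \eqref{eq:s1} and $w=\kappa\delta^2$. If $\kappa$ is small, the term $\delta^2\fs I$ absorbs $CwI$, and we get
\begin{equation}\label{eq:case2}
\Gamma\ge c\big((s^2+\kappa\delta^4)a^2+\delta^2|\Delta z|^2\big).
\end{equation}
Now $|\Delta\nu|\le wa$, so \eqref{eq:xi} gives $\Delta\xi=(0,\dot\vartheta(z)\Delta\lambda)+O(|\Delta z|+wa)$. As $\tau_1=\delta\dot\vartheta(z)$ at $x$, the matrix $X=\Delta A$ satisfies
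$$|X|\le C(a+\delta|\Delta z|),\qquad|X^1-\tau_1X^2|\le C(\delta^2a+\delta|\Delta z|).$$
Since $\rho(x)=0$, these bounds and \eqref{eq:case2} imply \eqref{eq:twopoint}, with $c_0$ depending on $\kappa$.

\medskip
\emph{Case 3: all other pairs.} Let $a_i\equiv|\Delta\p_iU^i|$ and $b\equiv a_1+s^2a_2$. The off-diagonal entries of $\D U$ are $O(w)$, and $\Delta A-\Delta\D U$ is $O(\delta)$ and has equal rows. Hence
$$\mc G(x,\Delta A)+\delta^4|\Delta A|^2\le C(b+\delta^2),$$
and it is enough to prove that
\begin{equation}\label{eq:case3}
\Gamma\ge c\,(b+\delta^2).
\end{equation}
By \eqref{eq:V0}, the contribution of $f_0$ and $V_0$ to $\Gamma$ is
$$\Delta f_0-\nabla^\perp V_0\cdot\Delta\nabla(U^2-U^1)=\frac{b}{(1+|s|)^2}+O(w)\ge\frac b4-Cw .$$
Define
$$\Gamma_2\equiv\begin{cases}\Delta W-\Sigma\cdot\Delta\xi&\text{if }|s|>s_1,\\ \Delta W-\Sigma\cdot\Delta\xi-Y\cdot\Delta\nabla U^2-\dot\eta(z)\,\Delta\xi\wedge\Delta\nabla U^2&\text{if }|s|\le s_1 .\end{cases}$$
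The remaining terms of $\Gamma$ add up to $\delta^2\Gamma_2+O(\delta(b+w))$. For $|s|>s_1$ this follows from $a_1+a_2\le Cb$ and $\det\Delta A=O(a_1+a_2+w)$. For $|s|\le s_1$ it follows from $\chi=1$ near $x$ and $\det\Delta A=\delta\,\Delta\xi\wedge\Delta\nabla U^2+O(a_1+w)$. We will show that
\begin{equation}\label{eq:G2bound}
\Gamma_2\ge c-C(b+w).
\end{equation}
Then $\Gamma\ge(\frac14-C\delta)b+(c-C\kappa)\delta^2$, which gives \eqref{eq:case3} for small $\kappa$ and $\delta$.

We use the following observation. In the layer contained in $\mc C$, both $\xi$ and $W$ are smooth functions of $(p,z)$, while $\nu$ and $z$ vary by $O(w)$ along a circular arc. So along such an arc $\xi$ and $W$ vary by at most $C(|\Delta\lambda|+w)$. By symmetry, the analogous bound holds in every layer.

Suppose that $|s|>s_1$. Since $\Gamma_2$ is bounded, \eqref{eq:G2bound} is trivial if $a_1+a_2\ge2$. Otherwise $y$ lies in one of the two layers adjacent to the sector of $x$. We move $y$ along a circular arc, within this layer, to a point $\bar y$ on the boundary of that sector. This changes $\Gamma_2$ by at most $C(b+w)$. As $d_\T(x,\bar y)\ge s_1/2$, Proposition \ref{prop:spiral}\ref{s:sector} gives $\Gamma_2(x,\bar y)\ge c$.

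Suppose that $|s|\le s_1$. Again \eqref{eq:G2bound} is trivial if $a_1=2$. Otherwise $y$ lies in $\mc C'\setminus\mc C$ or in one of the two layers around the $x_2$-axis. In the latter case we move $y$ to $\p\mc C'$ as before, at a cost of $C(a_1+w)$. For $y\in\mc C'\setminus\mc C$, we have $\Gamma_2\ge c$ by \eqref{eq:G2}, \eqref{eq:s1} and Proposition \ref{prop:spiral}\ref{s:far}. This proves \eqref{eq:G2bound}, and hence \eqref{eq:twopoint}.

\medskip
It remains to see that $A$ is an embedding. It is an immersion in the sectors, by Proposition \ref{prop:spiral}\ref{s:sector}. In the layer contained in $\mc C$, the function $A^2-A^1$ depends only on $s$ and has nonzero derivative, while $\p_tA^1=\delta\,\p_t\xi\ne0$. So $A$ is an immersion there too.

If $A(x)=A(y)$, then $\Gamma(x,y)=-\Gamma(y,x)$, so both vanish. This excludes Case 3. In Case 2 it forces $\Delta\lambda=0$ and $\Delta z=0$, by \eqref{eq:case2}. Thus $x$ and $y$ lie in the same sector, or on the same ray with $z(x)=z(y)$. By Proposition \ref{prop:spiral}\ref{s:sector} and \ref{s:cone}, they coincide in $\T$.
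\end{proof}

From now on $\kappa$ and $c_0$ are fixed, and constants may depend on them.

\section{A strongly polyconvex extension}\label{sec:ext}

We now pass from the two-point inequality to an integrand. The argument follows \cite[Section 3]{GT}.

\begin{proposition}\label{prop:ext}
Let $K\subset\R^{2\times2}$ be a compact, smoothly embedded submanifold without boundary, and let $f,\pi\colon K\to\R$ and $P\colon K\to\R^{2\times2}$ be smooth. Let $\mc H\colon K\times\R^{2\times2}\to[0,\infty)$ be smooth and convex in the second variable, with $\mc H(A,0)=0$ and $\mc H(A,X)\le C(1+|X|^2)$. Put
$$S_A(B)\equiv f(A)+P(A):(B-A)+\pi(A)\det(B-A)+\mc H(A,B-A).$$
Assume that, for some $c>0$,
$$f(B)\ge S_A(B)+c|B-A|^2\qquad\text{for all }A,B\in K .$$
Then there is a smooth, strongly polyconvex $F\colon\R^{2\times2}\to\R$, with bounded second derivatives, such that $F=f$ on $K$ and $F\ge S_A$ on $\R^{2\times2}$ for every $A\in K$.
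\end{proposition}

\begin{proof}
Write $M(B)=(B,\det B)$. Let $\tilde S_A(B,d)$ be obtained from $S_A(B)$ by replacing $\det(B-A)$ with $d-\cof A:B+\det A$. Then $\tilde S_A$ is convex and $\tilde S_A\circ M=S_A$. For small $\e>0$, let
$$\varphi_A(B,d)\equiv\tilde S_A(B,d)+2\e|B-A|^2-\e|B|^2+\e\Big(\sqrt{1+(d-\det A)^2}-1\Big),\qquad G_0\equiv\max_{A\in K}\varphi_A .$$
On bounded sets, the Hessians of the functions $\varphi_A$ are uniformly positive definite. Hence $G_0$ is strongly convex on bounded sets. If $\e$ is small, the hypothesis gives
$$\varphi_A(M(B))\le\varphi_B(M(B))-\tfrac c2|A-B|^2,\qquad\varphi_B(M(B))=f(B)-\e|B|^2,\qquad A,B\in K .$$
So at every point of $M(K)$ the maximum defining $G_0$ is unique and nondegenerate. By compactness and the implicit function theorem, $G_0$ is smooth in a neighborhood $O$ of $M(K)$.

Take $\zeta\in C_c^\infty(O,[0,1])$ with $\zeta=1$ near $M(K)$. Let $G_0^\varrho$ be the mollification of $G_0$ at scale $\varrho$ with a nonnegative radial kernel, and set $G_1\equiv\zeta G_0+(1-\zeta)G_0^\varrho$. This function is smooth, and $G_1\ge G_0$ by Jensen's inequality. Outside $\supp\zeta$ it equals the convex function $G_0^\varrho$, and on $\supp\zeta$ it converges to $G_0$ in $C^2$ as $\varrho\to0$. Thus $G_1$ is convex for small $\varrho$. Moreover $G_1(M(B))\le C_1(1+|B|^2)$ for some $C_1>0$.

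Let $\widetilde{\max}\ge\max$ be a smooth convex function of two variables, nondecreasing in each, which equals the maximum when the variables differ by at least $1$. Define
$$F(B)\equiv\e|B|^2+\widetilde{\max}\big(G_1(M(B)),\ 2C_1|B|^2-C_2\big).$$
This function is smooth and strongly polyconvex, and $F\ge\e|\cdot|^2+\varphi_A\circ M\ge S_A$. If $C_2$ is large, then $F=f$ on $K$. Outside a compact set $F$ is a quadratic polynomial, so $F''$ is bounded.
\end{proof}

By Proposition \ref{prop:twopoint}, we can regard $f,P,\pi,\mc G$ as smooth functions on the torus $K\equiv A(\T)$ and apply Proposition \ref{prop:ext} with $\mc H=c_0\mc G$. We obtain an integrand $F$ such that $F(\D u)=f$ and \eqref{eq:support} holds for all $x\ne0$ and $X\in\R^{2\times2}$. This integrand depends on $\delta$, but we will only use these two properties.

\section{Minimality: proof of Theorem \ref{thm:main}}\label{sec:min}

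In this section $c$ and $C$ do not depend on $\delta$. For $j\in\mb Z$ and $e=(e_1,e_2)\in\{\pm1\}^2$, let
$$r_j\equiv4^{-j},\qquad\mc A_j\equiv\{r_j/4<|y|<8r_j\},\qquad D_{j,e}\equiv\{|y-r_je|<r_j/10\}.$$
The convex hull of $D_{j,e}\cup D_{j-1,e}$ lies in $\mc A_j\cap\{\rho=1\}$, and it is contained in a sector. For a map $\psi$ with values in $\R^2$, define
$$\ell_j(\psi)\equiv\frac14\sum_e(e_1,-e_2)\fint_{D_{j,e}}(\psi^1-\psi^2)\dd y\ \in\R^2 .$$
Then $\ell_j$ vanishes on constants and on $u$. For small $\omega\in\R^2$ we have $\ell_j(u(\cdot+\omega))=\omega$, so $\ell_j$ detects translations of $u$. The next lemma says that $q$ controls everything else.

\begin{lemma}\label{lem:poincare}
If $\delta$ is small and $\psi\in W^{1,2}(\mc A_j,\R^2)$ has average $\bar\psi$, then
$$r_j^{-2}\int_{\mc A_j}|\psi-\bar\psi|^2\dd y\le C\int_{\mc A_j}q(y,\D\psi)\dd y+C|\ell_j(\psi)|^2 .$$
\end{lemma}

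\begin{proof}
We only use the scale-invariant bounds \eqref{eq:b1} for $\tau_i$, so we may assume that $j=0$. We may also assume that $\bar\psi=0$. The functions $\tilde\psi^1\equiv\psi^1-\tau_1\psi^2$ and $\tilde\psi^2\equiv\psi^2-\tau_2\psi^1$ satisfy
$$\sum_{i=1}^2\int_{\mc A_0}\big(y_i^2|\nabla\tilde\psi^i|^2+|\tilde\psi^i-\psi^i|^2\big)\le CE,\qquad E\equiv\int_{\mc A_0}\big(q(y,\D\psi)+\delta^2|\psi|^2\big).$$
On a bounded Lipschitz domain $O$, the weighted Poincar\'e inequality
$$\inf_{k\in\R}\int_O|g-k|^2\le C_O\int_O\dist(y,\p O)^2\,|\nabla g|^2$$
holds for all $g\in W^{1,2}(O)$, see \cite{BS}. We apply it to $\tilde\psi^i$ in the two half-annuli $\mc A_0\cap\{\pm y_i>0\}$. This gives $a,b\in\R^2$ such that
$$\sum_{i=1}^2\int_{\mc A_0}|\psi^i-a_i-b_i\sgn y_i|^2\le CE .$$
Since $\bar\psi=0$, we have $|a|^2\le CE$. The definition of $\ell_0$ gives $|\ell_0(\psi)-b|^2\le CE$. Therefore $\int_{\mc A_0}|\psi|^2\le CE+C|\ell_0(\psi)|^2$, and for small $\delta$ we can absorb the term $\delta^2\int_{\mc A_0}|\psi|^2$.
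\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u$ be given by \eqref{eq:u} and let $F$ be the integrand of Section \ref{sec:ext}. Take $v\in u+W_0^{1,2}(\mb B^2,\R^2)$, and extend it by $u$ outside $\mb B^2$.

\medskip
\emph{Step 1: the centers.} Set $\omega_j=0$ for $j\le0$. Given $\omega_j$, let
$$d_j\equiv-\ell_j\big(v(\cdot+\omega_j)\big).$$
Note that $d_j=0$ for $j\le0$. If $|d_j|\le\sqrt\delta\,r_j$, we put $\omega_{j+1}\equiv\omega_j+d_j$ and continue. Otherwise we stop and set $j_*\equiv j$. If we never stop, we set $j_*\equiv\infty$.

Let $\zeta_j(y)=\zeta(|y|/r_j)$, where $\zeta$ is smooth and nonincreasing, with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$. Define
$$k\equiv\sum_{j<j_*}\zeta_jd_j,\qquad\Lambda(y)\equiv y+k(y).$$
The gradients $\nabla\zeta_j$ have disjoint supports, so $|\D k|\le C\sqrt\delta$. Thus $\Lambda$ is a bi-Lipschitz homeomorphism, equal to the identity outside $\mb B^2$. Moreover $k=\omega_j$ on $D_{j,e}$ for all $j\le j_*$. We set
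$$\psi\equiv v\circ\Lambda-u,\qquad X\equiv(\D v)\circ\Lambda-A,\qquad g\equiv\mc G(y,X(y)),\qquad g_j\equiv\int_{\mc A_j}g\dd y .$$
The functions $\psi\in W^{1,2}$, $X\in L^2$ and $g\in L^1$ vanish outside $\mb B^2$, and $\sum_jg_j\le3\int g$. Furthermore,
\begin{equation}\label{eq:Dpsi}
\D\psi=X+(A+X)\D k,\qquad\ell_j(\psi)=-d_j\quad\text{for }j\le j_* .
\end{equation}

\emph{Step 2: the motion of the centers.} Let $v_e(x)\equiv v^1(x)-v^2(x)-e_1x_1+e_2x_2$. For $j\le j_*$, the definition of $d_j$ can be rewritten as
$$\omega_j+d_j=-\frac14\sum_e(e_1,-e_2)\fint_{D_{j,e}}v_e\circ\Lambda\dd y .$$
The same formula with $j-1$ in place of $j$ gives $\omega_j$. Hence $d_j$ is a linear combination of the differences between the averages of $v_e\circ\Lambda$ on $D_{j,e}$ and on $D_{j-1,e}$.

On the convex hull of these two discs we have $A^1-A^2=(e_1,-e_2)$, so $(\nabla v_e)\circ\Lambda=X^1-X^2$. Also $|X^1-X^2|\le H(X)+\sqrt{2\delta H(X)}$, and $H(X)\le g$ there. By the $L^1$ Poincar\'e inequality,
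$$|d_j|\le C\big(g_j/r_j+\sqrt{\delta g_j}\big)\qquad\text{for }j\le j_* .$$
Combining this with the stopping rule, we obtain
\begin{equation}\label{eq:dj}
|d_j|^2\le C\sqrt\delta\,g_j\quad\text{for }j<j_*,\qquad\qquad\sqrt\delta\,r_{j_*}^2\le Cg_{j_*}\quad\text{if }j_*<\infty .
\end{equation}

By \eqref{eq:Dpsi} and \eqref{eq:Theta}, $q(y,\D\psi)\le C(g+|\D k|^2)$. In $\mc A_j$, the gradient $\D k$ involves only $d_j$ and $d_{j-1}$. If $\bar\psi_j$ is the average of $\psi$ on $\mc A_j$, then Lemma \ref{lem:poincare} and \eqref{eq:dj} give
\begin{equation}\label{eq:local}
\int_{\mc A_j}\Big(q(y,\D\psi)+r_j^{-2}|\psi-\bar\psi_j|^2\Big)\dd y\le C(g_j+g_{j-1})\qquad\text{for }j<j_* .
\end{equation}

\emph{Step 3: expansion of the energy.} Changing variables and using \eqref{eq:support},
$$\int_{\mb B^2}F(\D v)\dd x\ge\int_{\mb B^2}\big(f+P:X+\pi\det X+c_0g\big)\det\D\Lambda\dd y .$$
Put $Z\equiv X\,\D\Lambda=\D\psi-A\,\D k$. For $2\times2$ matrices the adjugate is linear, so
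$$\det\D\Lambda=1+\ddiv k+\det\D k,\qquad X\det\D\Lambda=Z+Z\adj\D k,\qquad\det X\det\D\Lambda=\det Z .$$
By \eqref{eq:EL}, the fields $P$ and $fI-A^{\mathsf T}P$ are divergence free away from the origin. Being bounded, they are divergence free in $\R^2$. The linear terms $P:\D\psi$ and $f\ddiv k-P:(A\,\D k)$ therefore have zero integral. As $F(\D u)=f$ and $\det\D\Lambda\ge\frac12$, we get
\begin{equation}\label{eq:expansion}
\mb E[v]-\mb E[u]\ge\int\Big(\frac{c_0}2\,g-C|\D k|^2+\mc B+\pi\det\D\psi\Big)\dd y,
\end{equation}
where $\mb E$ is the energy in $\mb B^2$ and
$$\mc B\equiv P:(\D\psi\adj\D k)-\pi\cof(A\,\D k):\D\psi .$$

\emph{Step 4: the error terms.} By \eqref{eq:dj}, $\int|\D k|^2\le C\sqrt\delta\int g$.

Next, $\mc B=\sum_{j<j_*}\mc T_j:\D\psi$, where $\mc T_j$ is bilinear in $d_j\otimes\nabla\zeta_j$ and $(P,\pi A)$, and has compact support in $\mc A_j$. Since $|L\cap\mc A_j|\le Cwr_j^2$ and $w=\kappa\delta^2$, the bounds \eqref{eq:b1}--\eqref{eq:b2} give $\|\D\mc T_j\|_{L^2}\le C|d_j|/r_j$. Integrating by parts, and using \eqref{eq:dj} and \eqref{eq:local},
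$$\Big|\int\mc T_j:\D\psi\Big|\le\frac{C|d_j|}{r_j}\,\|\psi-\bar\psi_j\|_{L^2(\mc A_j)}\le C\delta^{1/4}(g_j+g_{j-1}).$$

For the last term in \eqref{eq:expansion} we use the partition of unity
$$1=\zeta_{j_*-1}+\sum_{j<j_*}(\zeta_{j-1}-\zeta_j)\quad\text{a.e.},$$
where the first summand is absent if $j_*=\infty$. For $j<j_*$, the function $(\zeta_{j-1}-\zeta_j)\pi$ has compact support in $\mc A_j$. It is the sum of a function $\varpi$ supported in $\{|y_2|\le|y_1|/2\}$ and of a similar function with the roles of the two indices exchanged. Let $\varphi\equiv\psi^2-\bar\psi_j^2$ be the second component of $\psi-\bar\psi_j$. Two integrations by parts give
$$\int\varpi\det\D\psi=\int\varphi\,\nabla\varpi\wedge\nabla\psi^1=\int\varphi\,\nabla\varpi\wedge\big(\nabla\psi^1-\tau_1\nabla\psi^2\big)+\frac12\int|\varphi|^2\,\nabla\tau_1\wedge\nabla\varpi .$$
On the support of $\varpi$ we have $|\nabla\psi^1-\tau_1\nabla\psi^2|^2\le2q(y,\D\psi)$ and $|\nabla\varpi|+|\nabla\tau_1|\le C\delta/r_j$. By \eqref{eq:local}, the right-hand side is at most $C\delta(g_j+g_{j-1})$ in absolute value. The other half is treated in the same way.

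Finally, if $j_*<\infty$, we use the pointwise bound $|\pi\det\D\psi|\le C\delta(1+g)$, which follows from \eqref{eq:Dpsi} and \eqref{eq:Theta}. Together with the second inequality in \eqref{eq:dj}, it gives
$$\Big|\int\zeta_{j_*-1}\,\pi\det\D\psi\Big|\le C\delta\Big(r_{j_*}^2+\int g\Big)\le C\sqrt\delta\int g .$$

\emph{Step 5: conclusion.} Inserting these estimates in \eqref{eq:expansion}, and summing over $j$,
$$\mb E[v]-\mb E[u]\ge\Big(\frac{c_0}2-C\delta^{1/4}\Big)\int g\dd y .$$
The constants do not depend on $v$ or $\delta$, so we can fix $\delta$ such that the bracket is positive. Then $\mb E[v]\ge\mb E[u]$. If equality holds, then $g=0$ a.e. By \eqref{eq:dj}, $j_*=\infty$ and all the $d_j$ vanish, so $\Lambda$ is the identity. Since $q(y,\cdot)$ is positive definite when $y_1y_2\ne0$, we also have $X=0$ a.e. Hence $\D v=\D u$, and $v=u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
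For (1), let $B'$ be the upper left $2\times2$ block of $B\in\R^{m\times n}$, and let $B''$ collect the other entries. The integrand $F(B')+|B''|^2$ is smooth and strongly polyconvex, with bounded second derivatives. Consider the map $x\mapsto(u(x_1,x_2),0,\dots,0)$ and a competitor in $\mb B^n$, extended by this map outside the ball. Apply Theorem \ref{thm:main} to the first two components of the competitor, on almost every plane parallel to $\R^2\times\{0\}$. By Fubini's theorem our map is a minimizer. In case of equality, the first two components agree on almost every plane and the remaining components vanish.

For (2), let $\varrho>0$ be small, and replace $u$ by $x+\varrho u(x)$ and $F$ by $B\mapsto F((B-I)/\varrho)$. The new integrand is strongly polyconvex, since $\det((B-I)/\varrho)$ is an affine function of $(B,\det B)$. The new map is its unique minimizer, and it is a bi-Lipschitz homeomorphism with Jacobian larger than $\frac12$. Adding a nonnegative convex function of the determinant which vanishes on $[\frac12,\infty)$ does not change its energy, and does not decrease the energy of any competitor.
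\end{proof}

\end{document}
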